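\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Absolute continuity of the density of states]{Absolute continuity of the density of states for almost every smooth sampling function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one-dimensional Schr\"odinger operators generated by an arbitrary ergodic transformation whose orbits return at most polynomially fast. For almost every smooth sampling function, the density of states is absolutely continuous on the set of positive Lyapunov exponent, provided the invariant measure has dimension larger than one. For the cat map this gives absolute continuity on the whole real line, with no restriction on the size of the potential. Continuity of the Lyapunov exponent and Anderson localization are obtained along the way. The main theorem assumes no mixing, analyticity or large deviation estimate.
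\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an invertible, bimeasurable transformation of a Borel set $X\subseteq[0,1]^p$, and let $m$ be an ergodic invariant probability measure. Compact manifolds are included by means of a smooth embedding. A bounded Borel function $f:X\to\R$, the sampling function, generates the operators
\begin{equation}\label{eq_H}
(H_x\psi)(n)=\psi(n+1)+\psi(n-1)+f(T^nx)\psi(n),\qquad x\in X,
\end{equation}
on $\ell^2(\Z)$. If $\mu_x$ is the spectral measure of $H_x$ and $\delta_0$, the density of states is the average
\begin{equation}\label{eq_dos}
\kappa=\int\mu_x\ud m(x).
\end{equation}
We write $L(E)$ for the Lyapunov exponent and $\mathcal P=\{E\in\R:L(E)>0\}$. Background on these objects can be found in \cite{DF}.

For independent potentials with a bounded density, $\kappa$ is absolutely continuous by Wegner's estimate \cite{We}, which averages over the potential at one site while the others stay fixed. In a smooth dynamical system no such average is available, and it is a basic problem to decide whether $\kappa$ is absolutely continuous nevertheless.

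The known answers mainly concern rotations of the circle. Goldstein and Schlag \cite{GS2} proved absolute continuity in the regime $L>0$ for analytic $f$ and almost every frequency, and Avila and Damanik \cite{AD} treated the non-critical almost Mathieu operator. For several frequencies \cite{GS1} and for the skew-shift \cite{BGS}, analytic methods give moduli of continuity weaker than H\"older. For the cat map, Bourgain and Schlag \cite{BS} obtained H\"older continuity at small coupling, away from the center and the edges of the spectrum. Further results on hyperbolic maps are in \cite{ADZ1,ADZ2}. The usual input is a large deviation estimate, proved separately for each class of dynamics. Smoothness alone does not provide one: even over a rotation, the Lyapunov exponent is a discontinuous function of a $C^\infty$ cocycle \cite{WY}.

We solve the problem on $\mathcal P$ for almost every smooth sampling function. Apart from the dimension of $m$, the only hypothesis on the dynamics is the following.

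\begin{definition}\label{def_dioph}
The system $(X,T,m)$ is \emph{Diophantine} if there is $A>0$ such that $\inf_{n\neq0}|n|^A\,|T^nx-x|>0$ for $m$-a.e.\ $x$.
\end{definition}

Examples are Diophantine translations, skew-shifts, and every ergodic measure of positive entropy for a diffeomorphism of a compact manifold (Proposition \ref{prop_examples}).

To define ``almost every'', fix $\phi\in C^\infty(\R^p)$ with $0\le\phi\le1$, equal to $1$ on $[0,1]^p$ and supported in $[-1,2]^p$. For $j\ge0$ and $q\in\{0,\dots,2^j-1\}^p$ let $\phi_{j,q}(y)=\phi(2^jy-q)$, and put
\begin{equation}\label{eq_g}
g_t(y)=\sum_{j,q}e^{-j^2}\phi_{j,q}(y)\Big(t_{j,q,0}+\sum_{i=1}^p t_{j,q,i}\,y_i\Big).
\end{equation}
The $t_{j,q,i}$ are independent and uniform on $[-1,1]$; their joint law is $\PP$. The functions $g_t$ form a compact subset of $C^\infty$, and $g_t$ lies in any given neighborhood of $0$ with positive probability. A property holds for \emph{almost every smooth sampling function} if, for every smooth $f_0$, it holds for $f_0+g_t$ with probability one. This is the notion of genericity behind prevalence \cite{HSY}.

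A measure is \emph{$\delta$-continuous} if it vanishes on the null sets of the Hausdorff measure $h^\delta$. We put $\dim m=\inf\{\dim_HB:m(B)>0\}$. The main theorem requires no regularity of $T$ or $f_0$.

\begin{theorem}\label{thm_main}
Let $(X,T,m)$ be Diophantine, $f_0$ a bounded Borel function, and $\lambda\ge1$. For $\PP$-a.e.\ $t$, the sampling function $f=\lambda(f_0+g_t)$ has the following properties.
\begin{itemize}
\item[(i)] If $\dim m>1$, then $\kappa$ is absolutely continuous on $\mathcal P$. If $\dim m\le1$, then $\kappa$ is $\delta$-continuous on $\mathcal P$ for all $0<\delta<\dim m$.
\item[(ii)] For $m$-a.e.\ $x$, the spectrum of $H_x$ in $\mathcal P$ is pure point, with exponentially decaying eigenfunctions.
\item[(iii)] $L$ is continuous on $\R$.
\end{itemize}
\end{theorem}

\begin{cor}\label{cor_tori}
Let $m$ be Haar measure on a torus. The following hold for almost every smooth sampling function.
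\begin{itemize}
\item[(i)] If $T$ is a hyperbolic automorphism, then $\kappa$ is absolutely continuous on $\R$.
\item[(ii)] If $T$ is a Diophantine translation of $\T^d$, $d\ge1$, or a skew-shift of $\T^2$ with irrational frequency, then $\kappa$ is absolutely continuous on $\mathcal P$.
\end{itemize}
\end{cor}

At large coupling the restriction to $\mathcal P$ disappears with high probability, whatever the Diophantine system. This follows from an analog of the bounds of Herman \cite{He} and Sorets--Spencer \cite{SS}:

\begin{theorem}\label{thm_large}
In the setting of Theorem \ref{thm_main}, for every $\delta>0$,
\[
\lim_{\lambda\to\infty}\PP\Big(\inf_{E\in\R}L(E)\ge(1-\delta)\log\lambda\Big)=1.
\]
\end{theorem}

These results do not decide the question for a prescribed function, such as a cosine, and Theorem \ref{thm_main}(i) says nothing about the set where $L$ vanishes. Some bound on recurrence is necessary for Theorem \ref{thm_main}(ii), by Gordon's theorem \cite{Go}.

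The idea of varying the sampling function is not new. It was used by Chan \cite{Cha} for rotations at large coupling, and by Damanik and Gorodetski \cite{DG} for continuous almost periodic potentials. Closest to our setting is the work of Chulaevsky \cite{Chu}, who uses multiscale expansions similar to \eqref{eq_g} to prove parametric Wegner estimates and localization at large coupling. Those estimates hold in finite volume and on average over the coefficients, so they do not give absolute continuity for an individual $f$. Our passage from the absence of double resonances to localization follows the scheme of \cite{FMSS,DK}. The last step is the transversality method from the theory of projections of measures \cite{Ka,PS,HK}.

Sec.\ \ref{sec_prelim} collects standard facts. In Sec.\ \ref{sec_double} we exclude double resonances by spectral averaging and deduce a bound on the clustering of eigenvalues, valid for all energies at once. This bound replaces large deviation estimates. Sec.\ \ref{sec_haus} treats the distribution of a single localized eigenvalue. Theorem \ref{thm_main} is proved in Sec.\ \ref{sec_main}, and the examples are discussed in Sec.\ \ref{sec_ex}.

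\section{Determinants \& rank one perturbations}\label{sec_prelim}

We use spectral averaging in the following form; see \cite{SW}, or \cite[Theorem 1.1]{Ma}.

\begin{theorem}\label{thm_avg}
Let $H$ be a bounded self-adjoint operator and $\varphi$ a unit vector. If $\sigma_v$ is the spectral measure of $H+v\langle\varphi,\cdot\rangle\varphi$ and $\varphi$, then $\int_\R\sigma_v\ud v$ is Lebesgue measure.
\end{theorem}

For an interval $\Lambda=[a,b]\subset\Z$, let $H_\Lambda=H_{x,\Lambda}$ be the restriction of $H_x$ to $\Lambda$. Put $P_\Lambda(z)=\det(H_\Lambda-z)$, with $P_\emptyset=1$, and $G_\Lambda(z)=(H_\Lambda-z)^{-1}$. By Cramer's rule,
\begin{equation}\label{eq_cramer}
|G_\Lambda(z;n,a)|=\Big|\frac{P_{[n+1,b]}(z)}{P_\Lambda(z)}\Big|,\qquad
|G_\Lambda(z;n,b)|=\Big|\frac{P_{[a,n-1]}(z)}{P_\Lambda(z)}\Big|.
\end{equation}
The choice $n=b$ in the first identity shows that
\begin{equation}\label{eq_detlow}
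|P_\Lambda(z)|\ge\im z .
\end{equation}
Let $\Phi_\Lambda(z)$ be the transfer matrix across $\Lambda$. Then $|P_\Lambda(z)|\le\|\Phi_\Lambda(z)\|$, and for every real $E$,
\begin{equation}\label{eq_thouless}
L(E)=\inf_{k\ge1}\frac1k\int\log\|\Phi_{[0,k-1]}(E)\|\ud m=\int\log|y-E|\ud\kappa(y).
\end{equation}
The second equality is the Thouless formula \cite{CS}. As $L\ge0$, it shows that $\kappa$ has no atoms.

The next statement is standard. We include the proof because the exceptional set of $x$ must not depend on $E$.

\begin{prop}\label{prop_erg}
Fix $f$. For $m$-a.e.\ $x$ the following hold as $N\to\infty$, uniformly over all intervals $\Lambda\subseteq[-N,N]$.
\begin{itemize}
\item[(i)] For every continuous $F:\R\to\R$, $\tr F(H_\Lambda)=|\Lambda|\int F\ud\kappa+o(N)$.
\item[(ii)] For every $E\in\R$, $\sup_{|z-E|\le1/N}\log|P_\Lambda(z)|\le|\Lambda|L(E)+o(N)$.
\end{itemize}
\end{prop}

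\begin{proof}
For integrable $h$ and a.e.\ $x$, Birkhoff's theorem gives
\begin{equation}\label{eq_birk}
\max_{\Lambda\subseteq[-N,N]}\Big|\sum_{n\in\Lambda}h(T^nx)-|\Lambda|\int h\ud m\Big|=o(N).
\end{equation}
Taking $h(x)=\langle\delta_0,H_x^k\delta_0\rangle$ proves (i) for polynomials, hence for continuous $F$.

For (ii), let $h_{k,z}(x)=k^{-1}\log\|\Phi_{[0,k-1]}(z)\|$, and assume \eqref{eq_birk} for all $k$ and all rational $z$. Averaging over the $k$ ways of cutting $\Lambda$ into blocks of length $k$, we get
\[
\log\|\Phi_\Lambda(z)\|\le\sum_{n\in\Lambda}h_{k,z}(T^nx)+O(k).
\]
Given $E$ and $\epsilon>0$, choose $k$ with $\int h_{k,E}\ud m\le L(E)+\epsilon$. Since $h_{k,z}(x)$ is continuous in $z$ uniformly in $x$, we may replace $z$ by a rational number close to $E$ at the cost of $\epsilon$ per site.
\end{proof}

We shall also use the following evident property of the bumps in \eqref{eq_g}.

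\begin{lemma}\label{lem_bump}
For $y\in[0,1]^p$ and $0<r\le1$, there is a pair $(j,q)$ with $j\le C_p\log(2/r)$ such that $\phi_{j,q}(y)=1$, and $\phi_{j,q}(y')=0$ whenever $|y'-y|\ge r$.
\end{lemma}

\section{Double resonances}\label{sec_double}

From now on the system is Diophantine and $f=\lambda(f_0+g_t)$ with $\lambda\ge1$. For $0<c\le1$ let
\[
R_c=\{x:|T^nx-x|\ge c|n|^{-A}\text{ for all }n\ne0\}.
\]
Then $m(R_c)\to1$ as $c\to0$. We fix $c$ so that $R=R_c$ satisfies $m(R)>1/2$.

\begin{definition}\label{def_B}
Let $s\ge1$ be an integer. An eigenvalue of $H_{x,\Lambda}$ is \emph{$s$-visible} if its normalized eigenvector satisfies $|\psi(n)|^2\ge e^{-s/2}$ at some $n\in\Lambda$ with $T^nx\in R$.

The set $B_s=B_s(t)$ consists of those $x$ for which there are disjoint intervals $\Lambda,\Lambda'\subseteq[-s^5,s^5]$ such that an $s$-visible eigenvalue of $H_{x,\Lambda}$ lies within $2\lambda e^{-s}$ of the spectrum of $H_{x,\Lambda'}$.
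\end{definition}

\begin{prop}\label{prop_double}
For every $x$ and $s$, $\PP(x\in B_s)\le Ce^{-s/4}$, where $C$ depends only on $p$, $A$ and $c$. In particular, for $\PP$-a.e.\ $t$,
\begin{equation}\label{eq_summable}
\sum_{s}m(B_s)<\infty .
\end{equation}
\end{prop}

\begin{proof}
There are at most $(3s^5)^5$ triples $(\Lambda,\Lambda',n)$ as in Definition \ref{def_B}. Fix one, and apply Lemma \ref{lem_bump} with $y=T^nx\in R$ and $r=c(2s^5)^{-A}$. Then $j\le C\log(2s)$, and $\phi_{j,q}$ vanishes at $T^{n'}x$ for every other $n'\in[-s^5,s^5]$.

Freeze all coefficients except $\tau=t_{j,q,0}$. Then $H_{\Lambda'}$ is fixed, while $H_\Lambda$ depends on $\tau$ only through the term $\lambda e^{-j^2}\tau\langle\delta_n,\cdot\rangle\delta_n$. Let $I$ be the closed $2\lambda e^{-s}$-neighborhood of the spectrum of $H_{\Lambda'}$, and $\sigma_\tau$ the spectral measure of $H_\Lambda$ and $\delta_n$. By Theorem \ref{thm_avg},
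\[
\frac12\int_{-1}^1\sigma_\tau(I)\ud\tau\le\frac{e^{j^2}|I|}{2\lambda}\le6s^5e^{j^2-s}.
\]
On the event in question $\sigma_\tau(I)\ge e^{-s/2}$, so its probability is at most $6s^5e^{j^2-s/2}$. Summing over the triples proves the bound, and Fubini's theorem gives \eqref{eq_summable}.
\end{proof}

To apply Proposition \ref{prop_double}, we must allow for long stretches of the orbit outside $R$. Call $n$ a \emph{marker} if both $T^nx$ and $T^{n+1}x$ lie in $R$. A \emph{cell} is an interval $(n,n']$ between consecutive markers, and an interval is \emph{admissible} if it is a union of cells. Since $m(R\cap T^{-1}R)>0$, \eqref{eq_birk} shows that for a.e.\ $x$ the cells partition $\Z$, and those meeting $[-N,N]$ have length $o(N)$. Let $w(x)$ be the length of the cell containing $0$.

Put
\[
M=4\lambda\Big(2+\sup_{t}\sup_X|f_0+g_t|\Big),\qquad \ell_s=\max\Big\{1,\frac{s}{16\log M}\Big\}.
\]
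All spectra lie in $[-M/4,M/4]$, and at such energies the one-step transfer matrices have norm at most $M$. A cell is \emph{$s$-long} if its length exceeds $\ell_s$, and \emph{$s$-short} otherwise. Finally, $n_\Lambda(E,s)$ denotes the number of eigenvalues of $H_\Lambda$ in $[E-\lambda e^{-s},E+\lambda e^{-s}]$.

\begin{lemma}\label{lem_cells}
\begin{itemize}
\item[(i)] Let $s\ge20$. If the interval $\Lambda$ is a union of $s$-short cells and $|\Lambda|\le2s^2$, then every eigenvalue of $H_\Lambda$ is $s$-visible.
\item[(ii)] For every cell $\Gamma$ and every $E\in\R$,
\[
\sum_{s:\ \Gamma\text{ is $s$-long}}\big(n_\Gamma(E,s)+4\big)\le81\,|\Gamma|\log M .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\psi$ be a normalized eigenvector, extended by zero. There is a site $n_0$ with $|\psi(n_0)|^2\ge1/(2s^2)$; let $(n,n']$ be its cell. If this cell has length one, then $T^{n_0}x\in R$ and we are done. Otherwise its length is at most $s/(16\log M)$. Propagating the solution from $(n,n+1)$ to $n_0$ then gives
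\[
|\psi(n)|^2+|\psi(n+1)|^2\ge\frac{e^{-s/8}}{2s^2}\ge2e^{-s/2}.
\]
Both $T^nx$ and $T^{n+1}x$ lie in $R$, so the eigenvalue is $s$-visible.

(ii) Only integers $s\le s_1:=\lfloor16|\Gamma|\log M\rfloor$ occur in the sum. If $|E|>M/2$, all the counts vanish. Otherwise let $z=E+i\lambda e^{-s_1}$, so that $|y-z|\le M$ for every eigenvalue $y$. The number of $s\le s_1$ with $|y-E|\le\lambda e^{-s}$ is at most
\[
\log_+\frac{\lambda}{\max\{|y-E|,\lambda e^{-s_1}\}}\le\log\frac{M}{|y-z|}.
\]
We sum over $y$ and use \eqref{eq_detlow}:
\[
\sum_{s\le s_1}n_\Gamma(E,s)\le|\Gamma|\log M-\log|P_\Gamma(z)|\le|\Gamma|\log M+s_1 .
\]
Adding $4s_1$ gives the claim.
\end{proof}

The following estimate is the key to the proof. The ergodic theorem enters it only through functions that do not depend on the energy.

\begin{prop}\label{prop_count}
Assume \eqref{eq_summable}. For $m$-a.e.\ $x$ and every integer $s_0\ge20$,
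\[
\limsup_{N\to\infty}\ \frac1N\,\sup_{E,\,J}\ \sum_{s_0\le s\le N^{1/4}}n_J(E,s)\le\varepsilon(s_0).
\]
Here $E$ ranges over $\R$, $J$ ranges over the admissible intervals in $[-N,N]$, and
\begin{equation}\label{eq_eps}
\varepsilon(s_0)=\frac{32}{s_0}+8\sum_{s\ge s_0}m(B_s)+162\,(\log M)\,m\{w>\ell_{s_0}\}.
\end{equation}
In particular, the bound tends to zero as $s_0\to\infty$.
\end{prop}

\begin{proof}
Fix $E$, $J$ and $s$ with $20\le s\le N^{1/4}$. Let $k$ be the number of $s$-long cells in $J$. A \emph{block} is a maximal run of consecutive $s$-short cells in $J$ whose right endpoints lie in the same interval $(is^2,(i+1)s^2]$, $i\in\Z$. Each block has length at most $2s^2$, and there are at most $k+4N/s^2$ blocks.

Decouple $J$ into its blocks and its long cells. Removing one bond is a perturbation of rank two, and changes the number of eigenvalues in an interval by at most $2$. Therefore
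\begin{equation}\label{eq_split}
n_J(E,s)\le\sum_{\text{blocks }\Lambda}n_\Lambda(E,s)+\sum_{s\text{-long }\Gamma\subseteq J}\big(n_\Gamma(E,s)+4\big)+\frac{8N}{s^2}.
\end{equation}

Group the blocks according to the interval $Q=(is^4,(i+1)s^4]$ that contains their right endpoint. At most $4N/s^4$ intervals $Q$ occur, and they lie in $[-2N,2N]$. The blocks of a group are within distance $s^5$ of every point of $Q$.

Suppose that $T^nx\notin B_s$ for some $n\in Q$. By Lemma \ref{lem_cells}(i), at most one block of the group has $n_\Lambda(E,s)>0$, so the group contributes at most $2s^2$. Otherwise $T^nx\in B_s$ for all $n\in Q$, and the group contributes at most its total length, which is at most $2|Q|$. Hence
\[
\sum_{\text{blocks }\Lambda}n_\Lambda(E,s)\le\frac{8N}{s^2}+2\sum_{|n|\le2N}1_{B_s}(T^nx).
\]

Insert this in \eqref{eq_split} and sum over $s$. With $\beta=\sum_{s\ge s_0}1_{B_s}$, Lemma \ref{lem_cells}(ii) bounds the result by
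\[
\frac{32N}{s_0}+2\sum_{|n|\le2N}\beta(T^nx)+81\,(\log M)\,\#\{|n|\le N:w(T^nx)>\ell_{s_0}\}.
\]
This expression depends on neither $E$ nor $J$, and $\beta$ is integrable. Birkhoff's theorem completes the proof.
\end{proof}

We now introduce the truncated logarithms
\[
F_{E,s}(y)=\log\max\{|y-E|,\lambda e^{-s}\}.
\]

\begin{cor}\label{cor_det}
Assume \eqref{eq_summable}.
\begin{itemize}
\item[(i)] For all $E\in\R$ and $s_0\ge20$, $\ 0\le\int F_{E,s_0}\ud\kappa-L(E)\le\varepsilon(s_0)$.
\item[(ii)] Let $S=\lfloor N^{1/4}\rfloor$. For $m$-a.e.\ $x$ and every $E\in\R$,
\[
\tr F_{E,S}(H_J)\ge|J|L(E)-o(N),
\]
uniformly over admissible $J\subseteq[-N,N]$.
\end{itemize}
\end{cor}

\begin{proof}
The difference $F_{E,s}-F_{E,s+1}$ takes values in $[0,1]$ and vanishes for $|y-E|>\lambda e^{-s}$. For $s_0\le s_1\le S$, Proposition \ref{prop_count} therefore gives
\begin{equation}\label{eq_tel}
\tr F_{E,s_0}(H_J)-\tr F_{E,s_1}(H_J)\le(\varepsilon(s_0)+o(1))N .
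\end{equation}
Fix $s_1$, choose $|J|\ge N$, and let $N\to\infty$. By Proposition \ref{prop_erg}(i), $\int(F_{E,s_0}-F_{E,s_1})\ud\kappa\le\varepsilon(s_0)$. Letting $s_1\to\infty$ and using \eqref{eq_thouless} proves (i).

For (ii), take $s_1=S$ in \eqref{eq_tel}. By Proposition \ref{prop_erg}(i) and \eqref{eq_thouless}, the first trace is at least $|J|L(E)-o(N)$. Finally, $\varepsilon(s_0)$ can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_large}]
Since $F_{E,20}\ge\log\lambda-20$, Corollary \ref{cor_det}(i) gives
\[
\inf_E L(E)\ge\log\lambda-20-\varepsilon(20).
\]
If $T^{-1}x$, $x$ and $Tx$ lie in $R$, then $w(x)=1$. Thus $m\{w>1\}\le3m(X\setminus R)$. Choose $c$ so that $486\,m(X\setminus R)<\min\{\delta/2,1\}$. As $\log M=\log\lambda+O(1)$, the last term in \eqref{eq_eps} is at most $\frac\delta2\log\lambda+O(1)$. By Proposition \ref{prop_double}, $\EE\sum_s m(B_s)$ is bounded independently of $\lambda$. Markov's inequality now shows that the asserted bound fails with probability $O(1/\log\lambda)$.
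\end{proof}

\section{Distribution of a localized eigenvalue}\label{sec_haus}

We need the following density theorems. The first is due to Rogers and Taylor \cite{RT}; both can be found in \cite[Chapters 2 and 6]{Mat}. Here $B(y,r)$ is the closed ball.

\begin{theorem}\label{thm_RT}
Let $\eta$ be a finite Borel measure on a Euclidean space, and let $\delta>0$.
\begin{itemize}
\item[(i)] The set where $\limsup_{r\to0}r^{-\delta}\eta(B(y,r))=\infty$ has $h^\delta$-measure zero, and $\eta$ is $\delta$-continuous on its complement.
\item[(ii)] If $\eta$ is a measure on $\R$ and $\liminf_{r\to0}r^{-1}\eta(B(y,r))<\infty$ for $\eta$-a.e.\ $y$, then $\eta$ is absolutely continuous.
\end{itemize}
\end{theorem}

Fix $0<\alpha<\dim m$. For an integer $K\ge2$, the real unit vectors $\psi\in\ell^2(\Z)$ with
\begin{equation}\label{eq_K}
\psi(0)\ge K^{-1},\qquad|\psi(n)|\le Ke^{-|n|/K}\quad(n\in\Z)
\end{equation}
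form a compact set. Cover it by finitely many compact subsets $\mathcal K$ of diameter at most $1$. Any two vectors in the same $\mathcal K$ satisfy
\begin{equation}\label{eq_overlap}
\tfrac12\le\langle\psi,\psi'\rangle\le1 .
\end{equation}

By Theorem \ref{thm_RT}(i) and Definition \ref{def_dioph}, $X$ is covered up to a null set by countably many Borel sets $Y$ such that
\begin{equation}\label{eq_Y}
Y\subseteq R_{c'},\qquad m(B(y,r))\le C'r^\alpha\quad(y\in Y,\ r>0),
\end{equation}
with $c'$ and $C'$ depending on $Y$. For each $K$ we subdivide these sets, so that the diameter of $Y$ is as small as the next proof requires in terms of $K$, $c'$, $A$ and $p$. This yields a countable family of pairs $(\mathcal K,Y)$, independent of $t$.

Fix such a pair. Let $Z_t$ be the set of $x\in Y$ for which $H_x$ has an eigenvector in $\mathcal K$. By \eqref{eq_overlap}, the corresponding eigenvalue $e(t,x)$ is unique. Among the potentials bounded by $M$, those with an eigenvector in $\mathcal K$ form a compact set in the product topology, on which the eigenvalue is continuous. Hence $\{(t,x):x\in Z_t\}$ and $e$ are Borel. Define
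\[
\nu_t(B)=m\{x\in Z_t:e(t,x)\in B\}.
\]

Nothing is known about the set of $t$ for which a given $x$ lies in $Z_t$, so we do not differentiate $e$ in $t$. We compare two values of $t$ directly.

\begin{prop}\label{prop_trans}
For every $\theta>0$ there is $C$ such that, for all distinct $x,x'\in Y$ and all $\epsilon>0$,
\begin{equation}\label{eq_trans}
\PP\big(x,x'\in Z_t,\ |e(t,x)-e(t,x')|\le\epsilon\big)\le C\epsilon\,|x-x'|^{-1-\theta}.
\end{equation}
\end{prop}

\begin{proof}
Put $\rho=|x-x'|$, $N=\lceil2K\log(1/\rho)\rceil$ and $r=c'N^{-A}/2$. If the diameter of $Y$ is small enough, then
\begin{equation}\label{eq_small}
\rho\le r,\qquad K^2\sum_{|n|>N}e^{-2|n|/K}\le\rho^2,\qquad 3\rho\le\frac1{2\sqrt p\,K^2}.
\end{equation}
Apply Lemma \ref{lem_bump} to $x$ and $r$. Then $j=O(\log\log(1/\rho))$, and so $a:=\lambda e^{-j^2}$ satisfies $a^{-1}\le C\rho^{-\theta}$.

Choose $i$ with $|x_i-x'_i|\ge\rho/\sqrt p$, and let
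\[
h(y)=\phi_{j,q}(y)\,(y_i-x_i').
\]
Then $|h|\le1$ on $X$, $|h(x)|\ge\rho/\sqrt p$ and $h(x')=0$. Since $x,x'\in R_{c'}$, the points $T^nx$ and $T^nx'$ with $0<|n|\le N$ are at distance at least $r$ from $x$. Thus $h$ vanishes at all of them.

Write $(t_{j,q,0},t_{j,q,i})=(u-x_i'\tau,\tau)$. This change of variables preserves area, and $|u|\le2$. Freeze $u$ and all remaining coefficients, so that $f$ is a fixed function plus $a\tau h$.

Suppose that the event in \eqref{eq_trans} occurs for two values $\tau_1,\tau_2$. Let $e_1,e_2$ and $\psi_1,\psi_2\in\mathcal K$ be the corresponding eigenvalues and eigenvectors at $x$, and let $e_1',e_2'$ be the eigenvalues at $x'$. Self-adjointness gives
\begin{equation}\label{eq_green}
(e_1-e_2)\langle\psi_1,\psi_2\rangle=a(\tau_1-\tau_2)\sum_nh(T^nx)\psi_1(n)\psi_2(n),
\end{equation}
and the same identity holds at $x'$. Using \eqref{eq_K}, \eqref{eq_overlap} and \eqref{eq_small}, we obtain
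\[
|e_1-e_2|\ge a|\tau_1-\tau_2|\Big(\frac{\rho}{\sqrt p\,K^2}-\rho^2\Big),\qquad
|e_1'-e_2'|\le2a|\tau_1-\tau_2|\rho^2 .
\]
Consequently
\[
2\epsilon\ge|(e_1-e_1')-(e_2-e_2')|\ge\frac{a\rho}{2\sqrt p\,K^2}\,|\tau_1-\tau_2| .
\]
The values of $\tau$ for which the event occurs therefore form a set of diameter at most $4\sqrt p\,K^2\epsilon/(a\rho)$. Integrating over the frozen variables proves \eqref{eq_trans}.
\end{proof}

\begin{cor}\label{cor_nu}
For $\PP$-a.e.\ $t$, the measure $\nu_t$ is $\delta$-continuous for all $0<\delta<\min\{\alpha,1\}$. If $\alpha>1$, it is absolutely continuous.
\end{cor}

\begin{proof}
Let $0<\gamma\le1$ with $\gamma<\alpha$, and choose $\theta$ so that $\gamma(1+\theta)<\alpha$. A probability bounded by $v$ is also bounded by $v^\gamma$. Hence \eqref{eq_trans} and \eqref{eq_Y} give
\[
\EE\int\nu_t(B(E,\epsilon))\ud\nu_t(E)\le C\epsilon^\gamma\iint_{Y\times Y}\frac{\ud m(x)\ud m(x')}{|x-x'|^{\gamma(1+\theta)}}\le C''\epsilon^\gamma .
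\]
If $\delta<\gamma$, it follows that almost surely $\sum_{k\ge1}2^{k\delta}\nu_t(B(E,2^{-k}))<\infty$ for $\nu_t$-a.e.\ $E$. Then $\nu_t$ is $\delta$-continuous by Theorem \ref{thm_RT}(i), and it suffices to consider rational $\delta$. If $\alpha>1$, we take $\gamma=1$ and apply Fatou's lemma and Theorem \ref{thm_RT}(ii).
\end{proof}

\section{Proof of the main theorem (Theorem \ref{thm_main})}\label{sec_main}

Fix $t$ satisfying \eqref{eq_summable}. By Corollary \ref{cor_det}(i), $L$ is the uniform limit of the continuous functions $E\mapsto\int F_{E,s}\ud\kappa$. This proves part (iii). We prove (ii) in Step 1 and deduce (i) in Step 2.

\medskip
\noindent\textbf{Step 1.} Let $x$ satisfy the conclusions of Proposition \ref{prop_erg} and Corollary \ref{cor_det}(ii). Assume also that the cells meeting $[-N,N]$ have length $o(N)$, and that $x\notin B_s$ for all large $s$. By the Borel--Cantelli lemma, these conditions hold for $m$-a.e.\ $x$.

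By Shnol's theorem (see \cite{DF}), the spectral measures of $H_x$ are carried by the energies $E$ for which $H_xu=Eu$ has a nonzero solution with $|u(n)|\le C(1+|n|)$. It is enough to show that any such $u$ decays exponentially when $L=L(E)>0$. Since $u$ cannot vanish at two consecutive sites, there is $n_0$ with $T^{n_0}x\in R$ and $u(n_0)\ne0$.

Let $k\in\Z$ with $|k|$ large, and put
\[
N=2|k|,\qquad S=\lfloor N^{1/4}\rfloor,\qquad\eta=\lambda e^{-S}.
\]
Choose admissible intervals $J_0$ and $J_1$ whose endpoints are within $o(N)$ of $\pm N/8$ and of $k\pm N/8$, respectively. They are disjoint and contained in $[-N,N]$.

Let $(J,n)$ be $(J_0,n_0)$ or $(J_1,k)$, and suppose that
\begin{equation}\label{eq_cond}
|z-E|\le\eta,\qquad\log|P_J(z)|\ge\tr F_{E,S}(H_J).
\end{equation}
Then \eqref{eq_cramer}, Proposition \ref{prop_erg}(ii) and Corollary \ref{cor_det}(ii) show that, for either endpoint $b$ of $J$,
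\begin{equation}\label{eq_decay}
|G_J(z;n,b)|\le e^{LN/8-LN/4+o(N)}\le e^{-LN/10}.
\end{equation}

We first show that $J_0$ is resonant. Condition \eqref{eq_cond} always holds for $z=E+i\eta$. If $J_0=[a,b]$ and $u_0$ is the restriction of $u$ to $J_0$, then
\[
(H_{J_0}-z)u_0=-i\eta u_0-u(a-1)\delta_a-u(b+1)\delta_b .
\]
Apply $G_{J_0}(z)$, evaluate at $n_0$, and expand the first term in the normalized eigenvectors $\psi_l$ of $H_{J_0}$, with eigenvalues $E_l$. Since $\|u_0\|\le CN^{3/2}$, \eqref{eq_decay} gives
\[
|u(n_0)|\le CN^{3/2}\sum_l\frac{\eta}{|E_l-z|}\,|\psi_l(n_0)|+CNe^{-LN/10}.
\]
The sum has at most $N$ terms, so one of them is at least $N^{-3}$. Both factors in that term are at most $1$. Hence
\[
|\psi_l(n_0)|\ge N^{-3},\qquad|E_l-E|\le N^3\eta .
\]
Put $s=\lfloor S/2\rfloor$. For large $N$, the eigenvalue $E_l$ is $s$-visible, $|E_l-E|\le\lambda e^{-s}$, and $s^5\ge N$.

Because $x\notin B_s$, the operator $H_{J_1}$ has no eigenvalue within $\lambda e^{-s}$ of $E$. As $\lambda e^{-s}\ge\eta$, condition \eqref{eq_cond} holds for $J=J_1$ and $z=E$. Expressing $u(k)$ through $G_{J_1}(E)$ and the values of $u$ next to $J_1$, we conclude from \eqref{eq_decay} that
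\[
|u(k)|\le CNe^{-LN/10}=2C|k|\,e^{-L|k|/5}.
\]
This proves (ii).

\medskip
\noindent\textbf{Step 2.} We may assume that $\dim m>0$. After removing a further null set of $t$, Corollary \ref{cor_nu} holds for all rational $\alpha\in(0,\dim m)$ and all the associated pairs $(\mathcal K,Y)$.

Let $B\subseteq\mathcal P$ be a Borel set. If $\dim m>1$, assume that $B$ has Lebesgue measure zero, and choose $\alpha>1$. If $\dim m\le1$, assume that $h^\delta(B)=0$ with $\delta<\dim m$, and choose $\alpha>\delta$. In both cases $\nu_t(B)=0$ for every pair $(\mathcal K,Y)$.

It follows that for $m$-a.e.\ $x$, no eigenvector of $H_x$ with eigenvalue in $B$ satisfies \eqref{eq_K}, whatever the value of $K$. On the other hand, by Step 1, the restriction of $\mu_x$ to $\mathcal P$ is carried by eigenvalues whose eigenvectors decay exponentially and do not vanish at $0$. Suitably normalized, each of these satisfies \eqref{eq_K} for some $K$. Therefore $\mu_x(B)=0$ for $m$-a.e.\ $x$, and $\kappa(B)=0$ by \eqref{eq_dos}. \qed

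\section{Examples}\label{sec_ex}

\begin{prop}\label{prop_examples}
The following systems are Diophantine:
\begin{itemize}
\item[(i)] Diophantine translations, hyperbolic toral automorphisms, and the skew-shift $(x_1,x_2)\mapsto(x_1+\omega,x_2+x_1)$ with $\omega$ irrational, each with Haar measure;
\item[(ii)] any bi-Lipschitz homeomorphism of a compact set $X$, with an ergodic measure of positive entropy.
\end{itemize}
\end{prop}

\begin{proof}
(i) For translations this is the usual Diophantine condition. Let $n\ne0$. For a hyperbolic automorphism, $T^nx-x$ is uniformly distributed on the torus. For the skew-shift, its second coordinate is uniformly distributed on $\T$. In both cases $m\{|T^nx-x|\le r\}\le Cr$, and the Borel--Cantelli lemma gives the claim with $A=2$.

(ii) This is a known consequence of the return time theorem of Ornstein and Weiss \cite{OW}. That theorem states that, for a finite partition with entropy $h$ under $T$, the first recurrence time of the length $k$ name of $x$ is $e^{(h+o(1))k}$ for a.e.\ $x$.

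Partition $X$ by a cubical grid so fine that $h>0$, and let $d(x)$ be the distance from $x$ to the hyperplanes of the grid. By Fubini's theorem, the grid can be positioned so that $\int d^{-1/2}\ud m<\infty$. Birkhoff's theorem then gives $d(T^ix)\ge c(x)(1+i)^{-2}$ for $i\ge0$, with $c(x)>0$ a.e.

Let $D\ge2$ be a Lipschitz constant for $T$. Let $n$ be large and $k=\lceil3h^{-1}\log n\rceil$. If $|T^nx-x|\le D^{-2k}$, then $x$ and $T^nx$ have the same name of length $k$. This forces $n\ge e^{hk/2}\ge n^{3/2}$, which is false. So $|T^nx-x|>D^{-2k}$, a polynomial lower bound. The same argument applies to $T^{-1}$, and periodic points form a null set.
\end{proof}

\begin{remark}
By part (ii), Theorems \ref{thm_main} and \ref{thm_large} apply to every ergodic measure of positive entropy for the standard map. No information on its rate of mixing is needed.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor_tori}]
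(i) Here $\dim m\ge2$, so $\kappa$ is absolutely continuous on $\mathcal P$ by Theorem \ref{thm_main}. Avila, Damanik and Zhang \cite{ADZ1} proved that, for a hyperbolic toral automorphism and a non-constant H\"older continuous $f$, the set $\{L=0\}$ is discrete. The function $f_0+g_t$ is almost surely non-constant, and $\kappa$ has no atoms. Hence $\kappa(\R\setminus\mathcal P)=0$.

(ii) Theorem \ref{thm_main} covers all cases except the rotation $x\mapsto x+\omega$ of $\T$, for which $\dim m=1$. In that case we argue as in Step 2, and it suffices to show that each $\nu_t$ is absolutely continuous. The bound \eqref{eq_Y} holds with $\alpha=1$, so the proof of Corollary \ref{cor_nu} shows that almost surely $\nu_t$ is $\delta$-continuous for every $\delta<1$.

Fix such a $t$. Let $x,x'\in Z_t$ be at distance $\rho$, with potentials $V,V'$, eigenvalues $e,e'$ and eigenvectors $\psi,\psi'\in\mathcal K$. As in \eqref{eq_green},
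\begin{equation}\label{eq_green2}
(e'-e)\langle\psi,\psi'\rangle=\sum_n\big(V'(n)-V(n)\big)\psi(n)\psi'(n).
\end{equation}
Thus $|e'-e|\le C\rho$. Green's formula on the half-line $n\ge1$ then gives
\[
\psi(0)\psi'(1)-\psi(1)\psi'(0)=O(\rho).
\]

Let $\chi=\psi'-\gamma\psi$ with $\gamma=\psi'(0)/\psi(0)\in[K^{-1},K]$. Then $\chi(0)=0$, $\chi(1)=O(\rho)$, and $(H_x-e)\chi=O(\rho)$ at every site. Hence $|\chi(n)|\le C^{|n|+1}\rho$. By \eqref{eq_K}, we also have $|\chi(n)|\le Ce^{-|n|/K}$. Together these bounds give $\|\chi\|\le C\rho^\beta$ for some $\beta\in(0,1)$ independent of $x$ and $x'$. Since $\psi$ and $\psi'$ are unit vectors and $\gamma>0$, it follows that $\|\psi-\psi'\|\le C\rho^\beta$. Now \eqref{eq_green2} becomes
\[
e'-e=v(x)(x'-x)+O(\rho^{1+\beta}),\qquad v(x)=\sum_n\frac{\mathrm df}{\mathrm dx}(x+n\omega)\,\psi(n)^2 .
\]

The image of $\{v=0\}$ under $e(t,\cdot)$ has Hausdorff dimension at most $1/(1+\beta)<1$. It is therefore $\nu_t$-null, and so $m\{v=0\}=0$. The rest of $Z_t$ is a countable union of sets on which $e(t,\cdot)$ is bi-Lipschitz. Preimages of Lebesgue null sets are thus null, which means that $\nu_t$ is absolutely continuous.
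\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} A. Avila and D. Damanik, \emph{Absolute continuity of the integrated density of states for the almost Mathieu operator with non-critical coupling}, Invent. Math. \textbf{172} (2008), 439--453.

\bibitem{ADZ1} A. Avila, D. Damanik and Z. Zhang, \emph{Schr\"odinger operators with potentials generated by hyperbolic transformations: I. Positivity of the Lyapunov exponent}, Invent. Math. \textbf{231} (2023), 851--927.

\bibitem{ADZ2} A. Avila, D. Damanik and Z. Zhang, \emph{Schr\"odinger operators with potentials generated by hyperbolic transformations: II. Large deviations and Anderson localization}, preprint, 2024.

\bibitem{BGS} J. Bourgain, M. Goldstein and W. Schlag, \emph{Anderson localization for Schr\"odinger operators on $\Z$ with potentials given by the skew-shift}, Comm. Math. Phys. \textbf{220} (2001), 583--621.

\bibitem{BS} J. Bourgain and W. Schlag, \emph{Anderson localization for Schr\"odinger operators on $\Z$ with strongly mixing potentials}, Comm. Math. Phys. \textbf{215} (2000), 143--175.

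\bibitem{Cha} J. Chan, \emph{Method of variations of potential of quasi-periodic Schr\"odinger equations}, Geom. Funct. Anal. \textbf{17} (2008), 1416--1478.

\bibitem{Chu} V. Chulaevsky, \emph{Anderson localization for generic deterministic operators}, J. Funct. Anal. \textbf{262} (2012), 1230--1250.

\bibitem{CS} W. Craig and B. Simon, \emph{Subharmonicity of the Lyaponov index}, Duke Math. J. \textbf{50} (1983), 551--560.

\bibitem{DF} D. Damanik and J. Fillman, \emph{One-dimensional ergodic Schr\"odinger operators. I. General theory}, Grad. Stud. Math. 221, Amer. Math. Soc., 2022.

\bibitem{DG} D. Damanik and A. Gorodetski, \emph{An extension of the Kunz--Souillard approach to localization in one dimension and applications to almost-periodic Schr\"odinger operators}, Adv. Math. \textbf{297} (2016), 149--173.

\bibitem{DK} H. von Dreifus and A. Klein, \emph{A new proof of localization in the Anderson tight binding model}, Comm. Math. Phys. \textbf{124} (1989), 285--299.

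\bibitem{FMSS} J. Fr\"ohlich, F. Martinelli, E. Scoppola and T. Spencer, \emph{Constructive proof of localization in the Anderson tight binding model}, Comm. Math. Phys. \textbf{101} (1985), 21--46.

\bibitem{GS1} M. Goldstein and W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. \textbf{154} (2001), 155--203.

\bibitem{GS2} M. Goldstein and W. Schlag, \emph{Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues}, Geom. Funct. Anal. \textbf{18} (2008), 755--869.

\bibitem{Go} A. Ya. Gordon, \emph{The point spectrum of the one-dimensional Schr\"odinger operator}, Uspekhi Mat. Nauk \textbf{31} (1976), 257--258.

\bibitem{He} M. Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. \textbf{58} (1983), 453--502.

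\bibitem{HK} B. Hunt and V. Kaloshin, \emph{How projections affect the dimension spectrum of fractal measures}, Nonlinearity \textbf{10} (1997), 1031--1046.

\bibitem{HSY} B. Hunt, T. Sauer and J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992), 217--238.

\bibitem{Ka} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika \textbf{15} (1968), 153--155.

\bibitem{Ma} C. A. Marx, \emph{Continuity of spectral averaging}, Proc. Amer. Math. Soc. \textbf{139} (2011), 283--291.

\bibitem{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.

\bibitem{OW} D. Ornstein and B. Weiss, \emph{Entropy and data compression schemes}, IEEE Trans. Inform. Theory \textbf{39} (1993), 78--83.

\bibitem{PS} Y. Peres and B. Solomyak, \emph{Absolute continuity of Bernoulli convolutions, a simple proof}, Math. Res. Lett. \textbf{3} (1996), 231--239.

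\bibitem{RT} C. A. Rogers and S. J. Taylor, \emph{The analysis of additive set functions in Euclidean space}, Acta Math. \textbf{101} (1959), 273--302.

\bibitem{SW} B. Simon and T. Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. \textbf{39} (1986), 75--90.

\bibitem{SS} E. Sorets and T. Spencer, \emph{Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials}, Comm. Math. Phys. \textbf{142} (1991), 543--566.

\bibitem{WY} Y. Wang and J. You, \emph{Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles}, Duke Math. J. \textbf{162} (2013), 2363--2412.

\bibitem{We} F. Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B \textbf{44} (1981), 9--15.

\end{thebibliography}

\end{document}
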